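# Base change and automorphic induction for GL(n) along non-normal cubic and dihedral extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/F$ be an extension of number fields of odd prime degree with dihedral Galois closure, for example a non-normal cubic extension. We prove that weak base change and automorphic induction along $K/F$ exist for $\mathrm{GL}(n)$, for every $n$ and with no local hypothesis. This gives new cases of the strong Artin conjecture, including the primitive four-dimensional symplectic case with projective image $E_{2^4}\rtimes D_{10}$.

## 1. Introduction

Write $\mathrm{rec}_v(\pi)$ for the local Langlands parameter of an isobaric automorphic representation $\pi$. If $\sigma$ is isobaric over a finite extension $K$ of $F$ and $v$ is a place of $F$, put
$$I_v(\sigma)=\bigoplus_{w\mid v}\mathrm{Ind}_{K_w}^{F_v}\,\mathrm{rec}_w(\sigma).$$
A *base change* of $\pi$ to $K$ is an isobaric $\pi_K$ with $\mathrm{rec}_w(\pi_K)=\mathrm{rec}_v(\pi)|_{K_w}$ for almost all $w\mid v$. An *automorphic induction* of $\sigma$ is an isobaric $\mathrm{AI}_K^F\sigma$ with parameter $I_v(\sigma)$ for almost all $v$. Langlands functoriality predicts that both always exist.

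### Previous results

- For cyclic extensions of prime degree, and hence for towers of them, both lifts exist in every rank (Langlands [La], Arthur–Clozel [AC]).
- For non-normal cubic extensions, Jacquet, Piatetski-Shapiro and Shalika [JPSS1, JPSS2] obtained induction from $\mathrm{GL}(1)$ and base change for $\mathrm{GL}(2)$. Their method also gives base change for $\mathrm{GL}(3)$.
- For $A_4$-quartic extensions, Wang [Wan] recently obtained induction from $\mathrm{GL}(1)$ and base change for $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$. Using Gan's adjoint lift [Ga], he deduced the last solvable three-dimensional case of the strong Artin conjecture.
- Other non-Galois cases, such as those of Harris [Ha], require algebraicity and regularity hypotheses over totally real or CM fields.

To my knowledge, non-normal cubic base change was open for every $n\ge4$, and non-normal cubic induction was open from $\mathrm{GL}(n)$ for every $n\ge2$. For dihedral extensions of prime degree at least $5$, even induction of general Hecke characters and base change for $\mathrm{GL}(2)$ were open.

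### New results

**Theorem A.** *Let $\ell$ be an odd prime, and let $K/F$ be an extension of number fields of degree $\ell$ whose Galois closure has dihedral group of order $2\ell$. Let $n\geq1$.*

1. *Every cuspidal representation of $\mathrm{GL}_n(\mathbb A_F)$ has a base change to $\mathrm{GL}_n(\mathbb A_K)$.*
2. *Every cuspidal representation of $\mathrm{GL}_n(\mathbb A_K)$ has an automorphic induction to $\mathrm{GL}_{n\ell}(\mathbb A_F)$.*

*In particular, both lifts exist in every rank for every cubic extension.*

**Corollary B.** *Let $\Gamma$ be a finite group having a nilpotent normal subgroup whose quotient is an elementary abelian $2$-group. Both lifts exist, in every rank, for every subextension of a Galois extension with group $\Gamma$. Every Artin representation with image $\Gamma$ is automorphic.*

This covers all groups with a nilpotent subgroup of index $2$, and all supersolvable groups of order $2^a3^b$.

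**Corollary C.** *Let $\rho:\mathrm{Gal}(\overline F/F)\to\mathrm{GSp}_4(\mathbb C)$ be irreducible with projective image $E_{2^4}\rtimes D_{10}$, where $E_{2^4}=(\mathbb Z/2)^4$ and $C_5\subset D_{10}$ acts without nonzero fixed points. Then $\rho$ is automorphic and $L(s,\rho)$ is entire.*

All lifts here are in the almost-everywhere sense defined above. We do not claim compatibility with the local Langlands correspondence at every place.

### Method

We follow the scheme of Martin [Ma], which goes back to Langlands' tetrahedral argument. One constructs the desired representation over a cyclic extension and descends it. This determines the Satake parameters at inert places only up to roots of unity. One then removes the ambiguity with an auxiliary invariant that can be computed on both sides.

Martin's invariant is the exterior square, which confines the argument to $\mathrm{GL}(4)$. We use unitary periods, which exist in every rank. By Jacquet's work, the unitary periods of a quadratic base change $\pi_E$ detect the Satake parameters of $\pi$, and not only their squares (§3). When $\pi_E$ is cyclically induced, we compute these periods by a new comparison of relative trace formulas (§5), modelled on the proof of cyclic induction [Ka, HH]. This proves induction under one local condition (§6). A converse theorem then removes the condition (§§7–8).

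## 2. Notation and standard facts

Let $L$ be the Galois closure of $K/F$, with
$$\mathrm{Gal}(L/F)=\langle \nu,c\mid \nu^\ell=c^2=1,\ c\nu c=\nu^{-1}\rangle,\qquad K=L^c,\qquad E=L^\nu .$$
Put $r=(\ell-1)/2$. Let $\eta$ and $\eta_K$ be the characters of $E/F$ and $L/K$. Let $\omega$ be a nontrivial idele class character of $E$ attached to $L/E$. Then $\omega\circ c=\omega^{-1}$, and
$$\mathrm{Ind}_K^F1=1\oplus\bigoplus_{j=1}^r\mathrm{Ind}_E^F\omega^j. \tag{2.1}$$

Call a finite place $v$ of $F$ *inert* if it is unramified in $L$ and inert in $E$. Above such a place, $K$ has one place $w_0$ with $K_{w_0}=F_v$, which is inert in $L$. It has $r$ further places $w_1,\dots,w_r$ with $K_{w_j}\cong E_v$, which split in $L$.

Cuspidal representations are taken to be unitary. We use strong multiplicity one for isobaric representations [JS]. We also use the following facts for a cyclic extension of prime degree $p$ ([AC, Ch. 3], [HT, Lemma VII.2.6]).

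- Base change and induction exist and have the expected parameters at every place.
- A Galois-invariant cuspidal representation has exactly $p$ descents. They are twists of one another by characters of the extension.
- The induction of a non-invariant cuspidal $\Sigma$ is cuspidal, and its base change is the sum of the conjugates of $\Sigma$. These inductions are exactly the cuspidal representations fixed by twisting by the characters of the extension. All other cuspidal representations have cuspidal base change.

**Lemma 2.1.** *Let $A_v=\bigoplus_i I_v(\sigma_i)$ and $B_v=\bigoplus_j I_v(\sigma'_j)$, for finitely many cuspidal representations $\sigma_i,\sigma_j'$ over finite extensions of $F$. Suppose $A_v\cong B_v$ for almost all $v$. Then $L(s,A_v)=L(s,B_v)$ at every finite place. If also $A_v\cong B_v$ at all archimedean places, then the $\varepsilon$-factors agree at every place.*

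*Proof.* The determinants are Hecke characters that agree almost everywhere, hence everywhere. Fix a finite $v$. Choose a finite-order Hecke character $\chi$ that is trivial at $v$ and highly ramified at the other finite places where $A$ and $B$ differ. At those places the twisted $\gamma$-factors agree, by Deligne's stability lemma [De, §4].

The global functional equations now express $\gamma(s,A_v)/\gamma(s,B_v)$ as a ratio of archimedean $\gamma$-factors. The first ratio is periodic under $2\pi i/\log q_v$. The zeros and poles of the second lie on finitely many horizontal lines. So neither has zeros or poles.

By [JS], the poles of $L(s,A_v)$ lie in $\Re s<1/2$ and those of $L(1-s,A_v^\vee)$ lie in $\Re s>1/2$. The same holds for $B_v$. Hence $L(s,A_v)$ and $L(s,B_v)$ have the same poles and are equal. Under the extra hypothesis the archimedean ratio is $1$, so the $\varepsilon$-factors agree as well. ∎

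## 3. Unitary periods detect the descent

In this section $E/F$ is any everywhere unramified quadratic extension in which the archimedean and dyadic places split. We will apply the result both to $E/F$ and to $L/K$.

Let $V$ be an $n$-dimensional Hermitian space over $E$ with a self-dual lattice $\Lambda$, and let $*$ denote the adjoint. Put
$$G=\mathrm{Res}_{E/F}\mathrm{GL}(V),\qquad X=\{x\in G:x^*=x\},\qquad x\cdot g=g^*xg .$$
Thus $X$ is the variety of nondegenerate Hermitian forms on $V$. For finite $v$, let $\mathbf K_v\subset G_v$ be the stabilizer of $\Lambda_v$, with volume $1$.

If $v=u\bar u$ splits in $E$, write $G_u=\mathrm{GL}(V_u)$. We identify $X_v$ with $G_u$ by projection, and $G_v$ with $G_u\times G_u$ by $g\mapsto(g_1,g_2)=((g_{\bar u}^*)^{-1},g_u)$. Then
$$x\cdot g=g_1^{-1}xg_2. \tag{3.1}$$

Let $A=\mathbb R_{>0}$, embedded diagonally in the archimedean centre, and put $[G]=AG(F)\backslash G(\mathbb A)$. For $f\in C_c^\infty(X(\mathbb A))$ and a cusp form $\phi$ on $[G]$, define
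$$\Theta_f(g)=\int_A\sum_{x\in X(F)}f(x\cdot ag)\,da,\qquad \mathcal P(f,\phi)=\int_{[G]}\Theta_f(g)\phi(g)\,dg .$$
Unfolding expresses $\mathcal P$ in terms of periods over unitary groups.

If $\mathcal P$ is nonzero on a cuspidal $\Pi$, then $\Pi\cong\Pi^c$. Indeed, (3.1) forces this at split places, and it is automatic at unramified inert places.

For finite $v$ and $k\ge0$, define two characteristic functions:

- $\Psi_{v,k}$, of $\{x\in X_v\cap\mathrm{End}(\Lambda_v):\mathrm{val}_v\det x=k\}$;
- $\Phi_{v,k}$, of $\{g\in M_n(\mathcal O_v):\mathrm{val}_v\det g=k\}$.

For an unramified representation with Satake parameter $t$, the function $\Phi_{v,k}$ acts on the spherical vector by a scalar $\lambda_k(t)$. Tamagawa's formula is
$$\sum_{k\ge0}\lambda_k(t)z^k=\det\bigl(1-q_v^{(n-1)/2}\,t\,z\bigr)^{-1}. \tag{3.2}$$
We use the same notation $\lambda_k$ for unramified representations and their parameters.

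We need two theorems of Jacquet, stated in the standard matrix model of $X$. Fix a nontrivial character $\psi$ of $\mathbb A_F/F$, and put $\psi_N(u)=\psi(\sum u_{i,i+1})$ for upper triangular unipotent $u$. A function $f'_v$ on $\mathrm{GL}_n(F_v)$ is a *Kloosterman transfer* of $f_v$ on $X_v$ if, for every invertible diagonal matrix $a$ over $F_v$,
$$\int_{N(F_v)^2} f'_v({}^tu_1au_2)\psi_N(u_1u_2)\,du_1du_2=\prod_{i=1}^{n-1}\eta_v(a_1\cdots a_i)\int_{N(E_v)}f_v({}^t\bar uau)\psi_N(u\bar u)\,du .$$
At a split place one can take $f'_v=f_v$.

**(J1)** [J1, Theorem 1]. *At an inert place of odd residue characteristic where $\psi_v$ is unramified, the characteristic function of all integral matrices is a Kloosterman transfer of that of all integral Hermitian matrices.*

The determinant is constant on the orbits above. Hence $\Phi_{v,k}$ is a transfer of $\Psi_{v,k}$ for every $k$.

**(J2)** ([J2]; see also [FLO, §10]). *Suppose $\pi$ and $\Pi=\pi_E$ are cuspidal, and $f'$ is a Kloosterman transfer of $f$ at every place. Then*
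$$\sum_{\phi\in\mathrm{OB}(\Pi)}\mathcal P(f,\phi)\overline{W(\phi)}=C\,\bigl(B_\pi(f')+B_{\pi\otimes\eta}(f')\bigr).$$

Here $\mathrm{OB}$ denotes an orthonormal basis, $W$ is the Whittaker coefficient, and $C\ne0$ depends only on measures. The Bessel distribution is
$$B_\pi(f')=\sum_{\phi\in\mathrm{OB}(\pi)}W^-(\pi(f')\phi)\overline{W(\phi)},$$
where $W^-$ is the Whittaker coefficient for the opposite unipotent subgroup.

**Proposition 3.1.** *Let $\pi$ and $\Pi=\pi_E$ be cuspidal and trivial on $A$. Let $S$ be a finite set of split places that contains the archimedean places, and suppose $\pi$ is unramified outside $S$. Identify the $\mathbf K^S$-fixed vectors of $\Pi$ with $\tilde\pi_S\otimes\pi_S$.*

*There is a constant $C_\pi\ne0$ with the following property. If $f=f_S\otimes\bigotimes_{v\notin S}\Psi_{v,k_v}$, with almost all $k_v=0$ and $\sum_{v\text{ inert}}k_v$ even, then*
$$\mathcal P(f,\tilde e\otimes e)=C_\pi\,\langle\tilde e,\pi_S(f_S)e\rangle\prod_{v\notin S}\lambda_{k_v}(\pi_v).$$

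*Proof.* The pairing $\mathcal P$ is $G(\mathbb A)$-invariant. After choosing a basis and translating, we may use the standard matrix model.

We can take $\psi$ unramified at every inert place. Indeed, the class of the different is a square by Hecke's theorem, and $E$ lies in the Hilbert class field. So a prime in that class splits in $E$. The assertion for a larger $S$ implies it for $S$, so we may assume that $\psi$ is unramified outside $S$.

Fix $\mathbf k=(k_v)$. By (3.1), Frobenius reciprocity and Schur's lemma,
$$\mathcal P(f,\tilde e\otimes e)=C_{\mathbf k}\langle\tilde e,\pi_S(f_S)e\rangle$$
for some constant $C_{\mathbf k}$. The left side of (J2) is therefore $C_{\mathbf k}\mathcal B(f_S)$, with $\mathcal B$ independent of $\mathbf k$.

By (J1) we can take $f'_{\mathbf k}=f_S\otimes\bigotimes\Phi_{v,k_v}$. The parity condition gives $\eta\circ\det=1$ on its support. So the right side of (J2) is
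$$2C\,B_\pi(f'_{\mathbf k})=2C\,B_\pi(f'_{\mathbf 0})\prod_v\lambda_{k_v}(\pi_v).$$
Both Whittaker coefficients are nonzero on the vectors that are spherical outside $S$. Hence $B_\pi(f'_{\mathbf 0})\ne0$ for some $f_S$. It follows that $C_{\mathbf 0}\neq0$ and $C_{\mathbf k}=C_{\mathbf 0}\prod_v\lambda_{k_v}(\pi_v)$. ∎

This is a global form of Hironaka's description of spherical functions on Hermitian matrices [Hi].

## 4. An auxiliary supercuspidal type

Return to the notation of §2, and put $n=m\ell$. Let $\mathfrak p$ be a finite place of $F$ that is unramified in $L$ with Frobenius of order $\ell$. It splits in $E$ and is inert in $K$. The place of $K$ above it, also written $\mathfrak p$, splits in $L$.

Let $\varpi$ be a uniformizer of $F_{\mathfrak p}$, and let $M/K_{\mathfrak p}$ be unramified of degree $m$. Put
$$\mathcal G=\mathrm{GL}_{F_{\mathfrak p}}(M),\qquad \mathcal H=\mathrm{GL}_{K_{\mathfrak p}}(M),\qquad \mathcal U=1+\varpi\,\mathrm{End}_{\mathcal O_{F_{\mathfrak p}}}(\mathcal O_M),\qquad \mathcal U'=\mathcal U\cap\mathcal H .$$
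Fix a character $\psi_0$ of $F_{\mathfrak p}$ that is trivial on $\varpi\mathcal O$ but not on $\mathcal O$. Let $\beta$ be a root of unity, of order prime to the residue characteristic, with $M=F_{\mathfrak p}(\beta)$. Define a character of $\mathcal U$ by
$$\theta_\beta(1+\varpi Z)=\psi_0(\mathrm{tr}_{F_{\mathfrak p}}\beta Z),$$
and let $\theta'_\beta$ be its restriction to $\mathcal U'$. These are the simplest of the types of Howe and Carayol.

Let $\beta=\beta_0,\dots,\beta_{\ell-1}$ represent the $\mathrm{Gal}(M/K_{\mathfrak p})$-orbits on the $F_{\mathfrak p}$-conjugates of $\beta$. Let $\varphi_\beta$ be the function supported on $\beta\,\mathcal U$ with $\varphi_\beta(\beta x)=\theta_\beta(x)^{-1}$. Put $\varphi'=\sum_i\varphi_{\beta_i}|_{\mathcal H}$.

**Lemma 4.1.**

1. *The character $\theta_\beta$ is nontrivial on $\mathcal U\cap N$, for the unipotent radical $N$ of every proper parabolic subgroup of $\mathcal G$. The same holds for $\theta'_\beta$ and $\mathcal H$.*
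2. *Let $\tau$ be an irreducible representation of $\mathcal H$ containing $\theta'_\beta$. Then $\tau$ is supercuspidal, it is not $\mathrm{Gal}(K_{\mathfrak p}/F_{\mathfrak p})$-invariant, and $\mathrm{tr}\,\tau(\varphi')\ne0$.*
3. *Let $\kappa$ be an unramified character of $F_{\mathfrak p}^\times$ of order $\ell$. There is $C>0$ such that, for all $\gamma\in\mathcal H$ that are regular semisimple in $\mathcal G$,*
$$\int_{\mathcal G_\gamma\backslash\mathcal G}\varphi_\beta(g^{-1}\gamma g)\kappa(\det g)\,dg=C\int_{\mathcal G_\gamma\backslash\mathcal H}\varphi'(h^{-1}\gamma h)\,dh .$$
*Both sides vanish unless the characteristic polynomial of $\gamma$ over $F_{\mathfrak p}$ is integral and congruent to that of $\beta$ modulo $\varpi$.*

*Proof.* (1) Otherwise the reduction of $\beta$ would preserve a nonzero proper subspace. But its characteristic polynomial is irreducible.

For the other parts we use the following fact:
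$$\delta\in\beta\,\mathcal U\ \text{ and }\ g^{-1}\delta g\in\beta\,\mathcal U\quad\Longrightarrow\quad g\in M^\times\mathcal U. \tag{4.1}$$
To see it, note that $\mathcal O_M$ and $g\mathcal O_M$ are rank one lattices over $\mathcal O[\delta]$, a discrete valuation ring with uniformizer $\varpi$. After scaling by a power of $\varpi$, the element $g$ therefore preserves $\mathcal O_M$. Its reduction centralizes that of $\beta$, which gives (4.1).

(2) By (1), a vector of type $\theta'_\beta$ and all its translates vanish in every proper Jacquet module. So $\tau$ is supercuspidal.

Suppose $g\in\mathcal H$ intertwines $\theta'_{\beta_i}$ with $\theta'_{\beta_j}$. Duality of lattices under the trace form shows that $g^{-1}\beta_i\,\mathcal U'g$ meets $\beta_j\,\mathcal U'$. Comparing characteristic polynomials over $K_{\mathfrak p}$ gives $i=j$, and then (4.1) gives $g\in M^\times\mathcal U'$.

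Thus $\tau$ contains no $\theta'_{\beta_i}$ with $i\ne0$, so it is not Galois-invariant. Also, the Hecke algebra of $\theta'_\beta$ is commutative, so the $\theta'_\beta$-isotypic space of $\tau$ is a line. The trace of $\varphi'$ is $\mathrm{vol}(\mathcal U')$ times the eigenvalue of $\tau(\beta)$ on this line.

(3) The vanishing is clear. In the remaining case, $\gamma$ is $\mathcal H$-conjugate to $\beta_it$ with $t\in1+\varpi\mathcal O_M$, for a unique $i$. As $\kappa\circ\det$ is trivial on $\mathcal H$, we may assume $\gamma=\beta_it$. The functions $\varphi_\beta$ and $\varphi_{\beta_i}$ are conjugate under $\mathrm{GL}(\mathcal O_M)$, where $\kappa\circ\det$ is also trivial. By (4.1), the two integrals equal $\theta_{\beta_i}(t)^{-1}$ times the volumes of $M^\times\backslash M^\times\mathcal U$ and $M^\times\backslash M^\times\mathcal U'$, respectively. ∎

Part (1) has a global consequence: **a continuous function on an automorphic quotient that transforms by $\theta_\beta^{\pm1}$, or by $(\theta'_\beta)^{\pm1}$, at one place is cuspidal.** Indeed, its constant term along $N$ at $g$ is unchanged by right translation by $\mathcal U\cap g^{-1}Ng$, and the character is nontrivial on that group.

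Call a cuspidal representation $\sigma$ of $\mathrm{GL}_m(\mathbb A_K)$ *toral at $\mathfrak p$* if $\sigma_{\mathfrak p}$ contains some $\theta'_\beta$. By Lemma 4.1(2), $\Sigma=\sigma_L$ is then cuspidal and not $\nu$-invariant. So $\Pi=\mathrm{AI}_L^E\Sigma$ is cuspidal. It is $c$-invariant, so there is a cuspidal $\pi$ on $\mathrm{GL}_n(\mathbb A_F)$ with
$$\pi_E=\Pi=\mathrm{AI}_L^E(\sigma_L). \tag{4.2}$$
We will show that $\pi$ or $\pi\otimes\eta$ is the induction of $\sigma$.

## 5. A comparison of relative trace formulas

**Proposition 5.1.** *Let $\sigma$ be a cuspidal representation of $\mathrm{GL}_m(\mathbb A_K)$, and let $n=m\ell$. Suppose there is a finite set $S=S_0\sqcup S_1$ of places of $F$ such that:*

- *every place in $S_0$ splits completely in $L$;*
- *$S_1$ is nonempty, and $\sigma$ is toral at every place in $S_1$;*
- *every place outside $S$ is finite, has residue characteristic greater than $n$, and is unramified for $L$ and $\sigma$.*

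*Let $\pi$ satisfy (4.2). For distinct inert places $v,v'$ and integers $k,k'\ge0$ with $k+k'$ even,*
$$\lambda_k(\pi_v)\,\lambda_{k'}(\pi_{v'})=\lambda_k(I_v(\sigma))\,\lambda_{k'}(I_{v'}(\sigma)). \tag{5.1}$$

The proof occupies the rest of this section. After twisting by a character $|\cdot|^{it}$, we may assume that all the representations are trivial on $A$.

Give $V=L^m$ the $E/F$-Hermitian form $\mathrm{tr}_{L/E}\sum_i c(a_i)b_i$. Since $L/F$ is everywhere unramified, $\Lambda=\mathcal O_L^m$ is self-dual. Define $G$ and $X$ as in §3, and put
$$H=\mathrm{Res}_{L/F}\mathrm{GL}_L(V)\subset G,\qquad Y=X\cap H .$$
The pair $(H,Y)$ is the pair of §3 for the extension $L/K$. Write $\omega(g)=\omega(\det_Eg)$. This character is trivial on $H(\mathbb A)$.

For $\mathbf f=f_1\otimes f_2$ on $X(\mathbb A)^2$ and $\mathbf f^H=f_1^H\otimes f_2^H$ on $Y(\mathbb A)^2$, we compare
$$J(\mathbf f)=\int_{[G]}\Theta_{f_1}\Theta_{f_2}\,\omega\,dg\qquad\text{and}\qquad J^H(\mathbf f^H)=\int_{[H]}\Theta_{f_1^H}\Theta_{f_2^H}\,dh .$$
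Both are extended linearly to finite sums of tensors.

### 5.1. Orbits

To $(x_1,x_2)\in X^2$ attach $\gamma=x_1^{-1}x_2$. The action of $g$ replaces $\gamma$ by $g^{-1}\gamma g$. Call a rational pair *elliptic* if $E[\gamma]$ is a field of degree $n$ over $E$.

The involution $z^\dagger=x_1^{-1}z^*x_1$ fixes $\gamma$ and acts as $c$ on $E$. The stabilizer of an elliptic pair is the anisotropic torus
$$T=\{z\in E[\gamma]:z^\dagger z=1\}.$$

**Lemma 5.2.** *The inclusion $Y\subset X$ gives a bijection from the $H(F)$-orbits of elliptic pairs in $Y(F)^2$ onto the $G(F)$-orbits of elliptic pairs in $X(F)^2$ for which $\omega|_{T(\mathbb A)}=1$. It preserves stabilizers.*

*Proof.* For an elliptic pair in $Y(F)^2$, the element $\gamma$ commutes with $L$. So $L\subset E[\gamma]$ and $T\subset H$. In particular, $\omega$ is trivial on $T(\mathbb A)$.

Conversely, suppose $\omega$ is trivial on $T(\mathbb A)$. For every idele $z$ of $E[\gamma]$, the relation $\omega\circ c=\omega^{-1}$ gives
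$$1=\omega(z/z^\dagger)=\omega(N_{E[\gamma]/E}\,z)^2 .$$
Since $\omega$ has odd order, $\omega\circ N_{E[\gamma]/E}=1$. By class field theory, $L$ embeds in $E[\gamma]$ over $E$.

There are $\ell$ such embeddings $\iota$. They have the same image, which is stable under $\dagger$. As $\iota$ varies, $\iota^{-1}\circ\dagger\circ\iota$ runs once through the $\ell$ reflections in $\mathrm{Gal}(L/F)$. So exactly one $\iota$ satisfies $\iota(z)^\dagger=\iota(cz)$.

By the Skolem–Noether theorem, we can translate the pair by $G(F)$ so that this $\iota$ is the given action of $L$ on $V$. The translating element is unique up to $H(F)$. Now $\dagger$ and $*$ agree on $L$, so $x_1$ commutes with $L$. So does $x_2=x_1\gamma$. This proves surjectivity and injectivity. ∎

### 5.2. Local matching

For $(y_1,y_2)\in Y^2$ and $\gamma=y_1^{-1}y_2$, put
$$D(\gamma)=\det\nolimits_E\bigl(1-\mathrm{Ad}\,\gamma\mid \mathrm{End}_EV/\mathrm{End}_LV\bigr),\qquad \Delta_v(\gamma)=|D(\gamma)|_v^{1/2}.$$
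The quantity $D(\gamma)$ is $c$-invariant, because $\gamma^*$ is $H$-conjugate to $\gamma$. For rational elliptic pairs we have $\prod_v\Delta_v(\gamma)=1$.

Say that $\mathbf f_v$ and $\mathbf f_v^H$ *match* if, for all $(y_1,y_2)\in Y_v^2$ with $\gamma$ regular semisimple in $G$,
$$\Delta_v(\gamma)\int_{T_v\backslash G_v}\mathbf f_v(y_1\cdot g,\,y_2\cdot g)\,\omega(g)\,dg=\int_{T_v\backslash H_v}\mathbf f_v^H(y_1\cdot h,\,y_2\cdot h)\,dh. \tag{5.2}$$
Here $T_v$ is the common stabilizer, with the same measure on both sides.

For $v\notin S$, let $b$ be the homomorphism from the spherical Hecke algebra of $G_v$ to that of $H_v$ that is dual to unramified induction from $L$ to $E$. Hecke operators act by
$$(f*\alpha)(x)=\int f(x\cdot g^{-1})\alpha(g)\,dg,$$
so that $\mathcal P(f*\alpha,\phi)=\mathcal P(f,\Pi(\alpha)\phi)$. Let $\Psi^H_{v,k}$ be the restriction of $\Psi_{v,k}$ to $Y_v$.

**Places split in $E$.** In the coordinates (3.1) we have $\omega(g)=\omega_u(\det g_1\det g_2)$. Substitute $z=g_1^{-1}y_1g_2$, and note that $\omega_u(\det y_1)=1$. Then (5.2) becomes
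$$\Delta_v(\gamma)\int_{G_{u,\gamma}\backslash G_u}\varphi(g^{-1}\gamma g)\,\omega_u^2(\det g)\,dg=\int_{G_{u,\gamma}\backslash H_u}\varphi^H(h^{-1}\gamma h)\,dh, \tag{5.3}$$
where $H_u=\mathrm{GL}_m(K\otimes F_v)$ and
$$\varphi(x)=\int f_1(z)f_2(zx)\,\omega_u(\det z)^{-1}dz,\qquad \varphi^H(x)=\int f_1^H(z)f_2^H(zx)\,dz .$$
This is the usual matching condition for cyclic automorphic induction. As $\ell$ is odd, the transfer factor of that theory is just $\Delta_v$. There are three cases.

*(a) $v\notin S$.* Equation (5.3) holds for every spherical $\varphi$, with $\varphi^H=b\varphi$. If $u$ splits in $L$, this is parabolic descent. If $u$ is inert in $L$, it is Waldspurger's fundamental lemma [Wal]. Hence, for every spherical $\alpha$,
$$\Psi_{v,0}\otimes(\Psi_{v,0}*\alpha)\quad\text{matches}\quad\Psi^H_{v,0}\otimes(\Psi^H_{v,0}*b\alpha). \tag{5.4}$$

*(b) $v\in S_0$.* Here $\omega_u=1$ and $H_u$ is a Levi subgroup of $G_u$. Choose $\varphi$ with nonzero trace on the representation parabolically induced from $\sigma_v$. Let $\varphi^H$ be its normalized parabolic descent. Then (5.3) holds and $\mathrm{tr}\,\sigma_v(\varphi^H)\ne0$. Both functions are finite sums of convolutions, by Dixmier–Malliavin if $v$ is archimedean. So they come from a matching pair $\mathbf f_v,\mathbf f_v^H$.

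*(c) $v\in S_1$.* Take
$$\mathbf f_v=\frac{\theta_\beta 1_{\mathcal U}}{\mathrm{vol}\,\mathcal U}\otimes\varphi_\beta,\qquad \mathbf f_v^H=C\sum_i\frac{\theta'_{\beta_i}1_{\mathcal U'}}{\mathrm{vol}\,\mathcal U'}\otimes\varphi_{\beta_i}|_{\mathcal H}.$$
Then $\varphi=\varphi_\beta$ and $\varphi^H=C\varphi'$. They match by Lemma 4.1(3), since $\Delta_v(\gamma)=1$ whenever the integrals are nonzero. Again $\mathrm{tr}\,\sigma_v(\varphi^H)\ne0$.

**Inert places.** Here $\omega_v=1$. We have $V_v=\bigoplus_{j=-r}^rV_j$, according to the idempotents $e_j$ of $L\otimes F_v\cong E_v^\ell$, which we number so that $e_j^*=e_{-j}$. The group $H_v=\prod_j\mathrm{GL}(V_j)$ is a Levi subgroup of $G_v$. Put
$$\mathfrak n_d=\bigoplus_j\mathrm{Hom}(V_j,V_{j-d}),\qquad\mathfrak n=\bigoplus_{d>0}\mathfrak n_d,\qquad N=1+\mathfrak n,\qquad P=H_vN.$$
The involution $*$ preserves each $\mathfrak n_d$. Let $\mathfrak n^+$ be its fixed space in $\mathfrak n$. Give the integral points of all these groups volume $1$, and let $|\cdot|$ be the extension of $|\cdot|_v$ to $E_v$. Define
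$$f^P(y)=|\det y|^{-mr}\int_{\mathfrak n^+}f(y+Z)\,dZ\qquad(y\in Y_v).$$

**Lemma 5.3.** *Let $f,f_1,f_2\in C_c^\infty(X_v)$ be $\mathbf K_v$-invariant.*

1. *$f_1\otimes f_2$ matches $f_1^P\otimes f_2^P$.*
2. *$(f*\alpha)^P=f^P*b\alpha$ for every spherical $\alpha$.*
3. *$\Psi_{v,k}^P=q_v^{kmr}\,\Psi^H_{v,k}$.*

*In particular, (5.4) also holds at inert places.*

*Proof.* For $h=(h_j)\in H_v$, the $E_v$-determinants of left and right multiplication by $h$ on $\mathfrak n$ have absolute values
$$\prod_j|\det h_j|^{m(r-j)}\qquad\text{and}\qquad\prod_j|\det h_j|^{m(r+j)}. \tag{5.5}$$
If $y\in Y_v$, then $|\det y_j|=|\det y_{-j}|$. So both products equal $|\det y|^{mr}$, and $|\det(\mathrm{Ad}\,y\mid\mathfrak n)|=1$.

(1) Consider the map
$$N\to\mathfrak n^+\times\mathfrak n^+,\qquad u\mapsto(y_1\cdot u-y_1,\ y_2\cdot u-y_2).$$
It is triangular for the grading by $d$. Its linear part is
$$Z\mapsto(Z^*y_1+y_1Z,\ Z^*y_2+y_2Z).$$
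Extend scalars to $E_v$. This respects the integral structures, since $E_v/F_v$ is unramified, and it makes $Z$ and $Z^*$ independent variables in $\mathfrak n$. Writing $Z^*=y_1Z'y_1^{-1}$, the linear part becomes
$$(Z,Z')\mapsto\bigl(y_1(Z'+Z),\ y_2(\gamma^{-1}Z'\gamma+Z)\bigr).$$
Its determinant has absolute value
$$|\det y_1\det y_2|^{mr}\,\bigl|\det(1-\mathrm{Ad}\,\gamma^{-1}\mid\mathfrak n)\bigr|=|\det y_1\det y_2|^{mr}\Delta_v(\gamma).$$
So the map is bijective, with this constant Jacobian. Hence
$$\Delta_v(\gamma)\int_Nf_1(y_1\cdot u)f_2(y_2\cdot u)\,du=f_1^P(y_1)f_2^P(y_2).$$
Replace $y_i$ by $y_i\cdot h$, integrate over $T_v\backslash H_v$, and use $G_v=H_vN\mathbf K_v$. This gives (5.2).

(2) Put $R(g)f(x)=f(x\cdot g)$. The group $N$ acts on $y+\mathfrak n^+$ preserving the measure, so $(R(u)f)^P=f^P$. By (5.5), the map $Z\mapsto h^*Zh$ on $\mathfrak n^+$ has modulus $\prod_j|\det h_j|^{2m(r+j)}$. Therefore
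$$(R(h)f)^P=\prod_j|\det h_j|^{-2mj}\,R(h)f^P=\delta_P^{1/2}(h)\,R(h)f^P.$$
The claim follows from the Iwasawa decomposition, because $b$ is the normalized constant term along $P$.

(3) We have $\det(y+Z)=\det y$. Also, $y+Z$ is integral exactly when $y$ and $Z$ are. ∎

### 5.3. The global identity

Fix $v,v',k,k'$ as in Proposition 5.1, and choose test functions as follows.

- At $S$, use the functions in (b) and (c).
- At $v$, use $\Psi_{v,0}\otimes\Psi_{v,k}$ and $\Psi^H_{v,0}\otimes q_v^{kmr}\Psi^H_{v,k}$. Do the same at $v'$ with $k'$.
- At all other places, use (5.4), with $\alpha$ in the spherical Hecke algebra away from $S\cup\{v,v'\}$.

Write $\mathbf f_{k,k'}$ and $\mathbf f^H_{k,k'}$ for the resulting functions when $\alpha=1$.

Because of the choice at $S_1$, all the series $\Theta$ are cuspidal. They are smooth of uniform moderate growth, so they are rapidly decreasing and square integrable.

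The same choice forces every contributing rational pair to be elliptic. For such a pair, $g^{-1}\gamma g$ lies in a fixed compact set, while $\gamma$ lies in no proper rational parabolic subgroup. By reduction theory, this confines $g$ to a compact subset of $[G]$. So we may unfold, with absolute convergence:
$$J(\mathbf f)=\int_A\ \sum_{(x_1,x_2)}\Bigl(\int_{T(F)\backslash T(\mathbb A)}\omega\Bigr)\int_{T(\mathbb A)\backslash G(\mathbb A)}\mathbf f(x_1\cdot g,\,x_2\cdot ag)\,\omega(g)\,dg\,da .$$
The sum runs over elliptic $G(F)$-orbits, and those with $\omega|_{T(\mathbb A)}\neq1$ contribute zero. The same expansion holds for $J^H$. Lemma 5.2, the local identities (5.2) and the product formula give
$$J(\mathbf f)=J^H(\mathbf f^H).$$

Now expand spectrally. For cuspidal $\Pi'$ on $[G]$ and $\Sigma'$ on $[H]$, put
$$J_{\Pi'}(\mathbf f)=\sum_{\phi\in\mathrm{OB}(\Pi')}\mathcal P(f_1,\omega\bar\phi)\,\mathcal P(f_2,\phi),\qquad J^H_{\Sigma'}(\mathbf f^H)=\sum_{\phi\in\mathrm{OB}(\Sigma')}\mathcal P(f_1^H,\bar\phi)\,\mathcal P(f_2^H,\phi).$$
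Let $\hat\alpha$ denote the Hecke eigenvalue of $\alpha$. Parseval's identity gives
$$\sum_{\Pi'}\hat\alpha(\Pi')\,J_{\Pi'}(\mathbf f_{k,k'})=\sum_{\Sigma'}\hat\alpha(\mathrm{AI}_L^E\Sigma')\,J^H_{\Sigma'}(\mathbf f^H_{k,k'}).$$
Both sums converge absolutely by Cauchy–Schwarz.

Each side is the integral of $\hat\alpha$ against a finite atomic measure on the compact space of unramified unitary Hecke characters of $G$ away from $S\cup\{v,v'\}$. By Stone–Weierstrass the two measures are equal. Take the atom belonging to $\Pi$.

By strong multiplicity one, only $\Pi$ remains on the left, and only the conjugates $\Sigma^{\nu^j}$ remain on the right. The involution $c$ sends $\Sigma^{\nu^j}$ to $\Sigma^{\nu^{-j}}$. So $\Sigma$ is the only $c$-invariant conjugate, and $\mathcal P$ vanishes on the others. Thus
$$J_\Pi(\mathbf f_{k,k'})=J^H_\Sigma(\mathbf f^H_{k,k'}). \tag{5.6}$$

### 5.4. Evaluation of both sides

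Proposition 3.1 for $L/K$ gives
$$J^H_\Sigma(\mathbf f^H_{0,0})=|C_\sigma|^2\prod_{t\in S}\mathrm{tr}\,\sigma_t(\varphi_t^H)\neq0. \tag{5.7}$$
Proposition 3.1 for $E/F$ gives
$$J_\Pi(\mathbf f_{k,k'})=\lambda_k(\pi_v)\lambda_{k'}(\pi_{v'})\,J_\Pi(\mathbf f_{0,0}). \tag{5.8}$$

In terms of the places $w_0,\dots,w_r$ of $K$ above $v$,
$$\Psi^H_{v,k}=\sum_{k_0+2k_1+\dots+2k_r=k}\ \bigotimes_j\Psi_{w_j,k_j}.$$
Only $w_0$ is inert in $L$, and $k_0\equiv k\pmod 2$. So Proposition 3.1 applies to every term of $\mathbf f^H_{k,k'}$, and gives
$$J^H_\Sigma(\mathbf f^H_{k,k'})=\mu_k(v)\,\mu_{k'}(v')\,J^H_\Sigma(\mathbf f^H_{0,0}), \tag{5.9}$$
where
$$\mu_k(v)=q_v^{kmr}\sum_{k_0+2k_1+\dots+2k_r=k}\ \prod_j\lambda_{k_j}(\sigma_{w_j}).$$

Let $t_j$ be the Satake parameter of $\sigma_{w_j}$. Since $mr+(m-1)/2=(n-1)/2$, formula (3.2) gives
$$\sum_k\mu_k(v)z^k=\det\bigl(1-q_v^{(n-1)/2}t_0z\bigr)^{-1}\prod_{j=1}^r\det\bigl(1-q_v^{n-1}t_jz^2\bigr)^{-1}.$$
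The right side is the series (3.2) for $I_v(\sigma)$. Hence $\mu_k(v)=\lambda_k(I_v(\sigma))$. Equations (5.6)–(5.9) now prove Proposition 5.1. ∎

## 6. Induction of toral representations

We remove the splitting hypotheses by auxiliary base change, a device familiar from [BR] and [Ha].

**Theorem 6.1.** *Let $\sigma$ be a cuspidal representation of $\mathrm{GL}_m(\mathbb A_K)$ that is toral at some place $\mathfrak p$. Then $\sigma$ has a cuspidal induction $\pi$. Moreover, $\mathrm{rec}_v(\pi)=I_v(\sigma)$ at every place $v$ that splits in $E$.*

*Proof.* Choose $\pi$ as in (4.2). The assertion at split places follows from (4.2), for both $\pi$ and $\pi\otimes\eta$.

Let $S_0$ be the set of places other than $\mathfrak p$ that are archimedean, or ramified for $L$ or $\sigma$, or of residue characteristic at most $m\ell$. Let $v,v'\notin S_0$ be distinct inert places. By the Grunwald–Wang theorem in prime degree, we can choose:

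- a quadratic extension $F_1/F$ with the same local algebras as $E/F$ at $S_0$;
- a cyclic extension $F'/F_1$ of degree $\ell$ whose completions above $S_0$ are those of $LF_1$.

We can also require that $\mathfrak p$, $v$ and $v'$ split completely in $F'$.

The group $\mathrm{Gal}(LF'/F')$ contains Frobenius elements of orders $\ell$ and $2$, so it is the full dihedral group. Every place of $F'$ above $S_0$ splits completely in $LF'$. The representation $\sigma_{KF'}$ has supercuspidal components above $\mathfrak p$, so it is cuspidal, and it is toral at those places. Proposition 5.1 therefore applies to $\sigma_{KF'}$ and $\pi_{F'}$. Since $v$ and $v'$ split completely in $F'$, equation (5.1) holds for $\pi$ and $\sigma$ themselves.

Let $a_v(z)$ and $b_v(z)$ be the series (3.2) for $\pi_v$ and $I_v(\sigma)$. Use the superscripts $+$ and $-$ for their even and odd parts.

Taking $k'=0$ in (5.1) gives $a_v^+=b_v^+$. The two parameters agree on restriction to $E_v$, so
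$$a_v(z)a_v(-z)=b_v(z)b_v(-z).$$
Hence $a_v^-=\pm b_v^-$. Taking $k$ and $k'$ odd in (5.1) gives
$$a_v^-(z)\,a_{v'}^-(z')=b_v^-(z)\,b_{v'}^-(z').$$
So the sign is the same at all inert $v\notin S_0$ with $b_v^-\ne0$. If it is $-1$, replace $\pi$ by $\pi\otimes\eta$. Then $a_v=b_v$ at every inert $v\notin S_0$. ∎

## 7. A converse theorem with toral twists

The next result is a variant of the converse theorem of Cogdell and Piatetski-Shapiro [CPS], and the proof follows theirs. Call $L(s,\Pi\times\tau)$ *nice* if it and its dual are entire, are bounded in vertical strips, and satisfy the standard functional equation.

**Proposition 7.1.** *Let $n\ge2$. Let $\Pi=\bigotimes\Pi_w$ be an irreducible admissible generic representation of $\mathrm{GL}_n(\mathbb A_K)$. Suppose its central character is automorphic and its Euler product converges absolutely in a half-plane. Fix $\mathfrak p$ as in §4.*

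*Suppose $L(s,\Pi\times\tau)$ is nice for every cuspidal $\tau$ on $\mathrm{GL}_{n-1}(\mathbb A_K)$ that is toral at $\mathfrak p$. Then $\Pi$ agrees at almost all places with an isobaric automorphic representation.*

*Proof.* Embed $\mathrm{GL}_{n-1}$ in the upper left corner. Let $Q$ be the standard parabolic subgroup of type $(n-1,1)$, let $Q^-$ be its opposite, and let $w_n$ be the long Weyl element. For a smooth vector $\xi\in\Pi$ with Whittaker function $W_\xi$, put
$$U_\xi(g)=\sum_\delta W_\xi(\delta g),\qquad U^-_\xi(g)=\sum_\delta W_\xi(w_n\,{}^t\delta^{-1}g),$$
where $\delta$ runs over $N_{n-1}(K)\backslash\mathrm{GL}_{n-1}(K)$. We use three facts from [CPS] and [JPSS1, §§12–13].

- The series converge locally uniformly and have moderate growth. They are left invariant under $Q(K)$ and $Q^-(K)$, respectively.
- The Whittaker coefficient of $U_\xi$ is $W_\xi$.
- If $\tau$ is cuspidal and $L(s,\Pi\times\tau)$ is nice, then $(U_\xi-U_\xi^-)\phi$ has integral zero over $\mathrm{GL}_{n-1}(K)\backslash\mathrm{GL}_{n-1}(\mathbb A_K)^1$ for every $\phi\in\tau$.

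Fix $\theta=\theta'_\beta$ as in §4, with $m=n-1$. Let $\tau_0$ be an irreducible representation containing $\theta$. It is supercuspidal, hence generic. The local Rankin–Selberg integral [JPSS3] gives a nonzero $\mathrm{GL}_{n-1}(K_{\mathfrak p})$-invariant pairing between $\Pi_{\mathfrak p}$ and an unramified twist of $\tau_0$. So there is $\xi_0\in\Pi_{\mathfrak p}$ that transforms by $\theta^{-1}$ and whose Whittaker function is not identically zero on $\mathrm{GL}_{n-1}(K_{\mathfrak p})$.

Let $\xi=\xi_0\otimes\xi'$, with $\xi'$ an arbitrary vector away from $\mathfrak p$. The restriction of $U_\xi-U_\xi^-$ to $\mathrm{GL}_{n-1}(\mathbb A_K)^1$ transforms by $\theta^{-1}$, so it is cuspidal. It pairs to zero with every cuspidal $\tau$ that does not contain $\theta$. By hypothesis, it also pairs to zero with every cuspidal $\tau$ that does. Hence it vanishes, and $U_\xi(1)=U_\xi^-(1)$.

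Let $\mathcal K\subset\mathrm{GL}_n(K_{\mathfrak p})$ be a principal congruence subgroup of positive level that fixes $\xi_0$. Varying $\xi'$ shows that $U_\xi=U^-_\xi$ on
$$G'=\mathcal K\times\mathrm{GL}_n(\mathbb A_K^{\mathfrak p}).$$
By block LU decomposition, every element of $\mathrm{GL}_n(K)\cap G'$ is the product of an element of $Q^-(K)\cap G'$ and an element of $Q(K)\cap G'$. So $U_\xi|_{G'}$ is left invariant under $\mathrm{GL}_n(K)\cap G'$.

Weak approximation gives $\mathrm{GL}_n(\mathbb A_K)=\mathrm{GL}_n(K)G'$. Thus $U_\xi|_{G'}$ extends uniquely to a left $\mathrm{GL}_n(K)$-invariant function. The extension has moderate growth, since finitely many rational translates of $G'$ cover a Siegel set. We obtain an equivariant map from $\bigotimes_{w\ne\mathfrak p}\Pi_w$ to the space of automorphic forms.

This map is nonzero. Otherwise $U_\xi$ would vanish on $Q(K)\mathrm{GL}_n(\mathbb A_K^{\mathfrak p})$, and by density on $Q(K_{\mathfrak p})\mathrm{GL}_n(\mathbb A_K^{\mathfrak p})$. Then $W_\xi$ would vanish there, contrary to the choice of $\xi_0$.

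So some irreducible automorphic representation agrees with $\Pi$ away from $\mathfrak p$. By Langlands' description of automorphic representations as constituents of representations induced from cuspidal ones, it agrees almost everywhere with an isobaric representation. ∎

## 8. Proof of Theorem A

### Base change

The case $n=1$ is class field theory. Let $\pi$ be cuspidal on $\mathrm{GL}_n(\mathbb A_F)$, with $n\ge2$.

**Step 1.** *Suppose that every place of $F$ not split in $E$ is finite and unramified for $\pi$.*

Let $\Pi_w$ be the representation with parameter $\mathrm{rec}_v(\pi)|_{K_w}$. Its exponents lie in $(-\frac12,\frac12)$, so it is generic. The representation $\Pi=\bigotimes\Pi_w$ has automorphic central character and a convergent Euler product.

Choose $\mathfrak p$ by Chebotarev's theorem. Let $\tau$ be cuspidal on $\mathrm{GL}_{n-1}(\mathbb A_K)$ and toral at $\mathfrak p$. Theorem 6.1 gives a cuspidal induction $\tau'$ of $\tau$.

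At places split in $E$, which include the archimedean ones, we have $\mathrm{rec}_v(\tau')=I_v(\tau)$. At the other places, these two parameters have the same $L$- and $\varepsilon$-factors by Lemma 2.1. This remains true after tensoring with $\mathrm{rec}_v(\pi)$, which is a sum of unramified characters there. Inductivity of the global factors now gives
$$L(s,\Pi\times\tau)=L(s,\pi\times\tau'),\qquad\varepsilon(s,\Pi\times\tau)=\varepsilon(s,\pi\times\tau'),$$
and likewise for the duals.

Since $(n-1)\ell>n$, the function $L(s,\pi\times\tau')$ is nice by Rankin–Selberg theory [JPSS3, GS]. Proposition 7.1 gives the base change.

**Step 2.** *The general case.*

If $\pi_E$ is not cuspidal, then $\pi=\mathrm{AI}_E^F\Pi_0$ for some $\Pi_0$, and $\mathrm{AI}_L^K(\Pi_{0,L})$ is the base change.

Suppose $\pi_E$ is cuspidal. Then $\pi_L$ is either cuspidal or a sum of $\ell$ distinct $\nu$-conjugates. In both cases exactly one summand is $c$-invariant, and $c$ exchanges the others in pairs. So exactly two isobaric representations over $K$ have base change $\pi_L$. Call them $\pi'_0$ and $\pi'_1=\pi'_0\otimes\eta_K$. Both have the required parameter at every place of $K$ that splits in $L$.

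Let $S$ consist of the archimedean places and the places ramified for $L$ or $\pi$. For inert $v\notin S$, put
$$\mathcal E_v=\{a\in\{0,1\}:\mathrm{rec}_{w_0}(\pi'_a)=\mathrm{rec}_v(\pi)\}.$$
We must show that these sets have a common element. They are subsets of a two-element set, so it suffices to show that $\mathcal E_v\cap\mathcal E_{v'}\ne\emptyset$ for all $v,v'$.

Choose a quadratic extension $F'/F$ that splits at $v$ and $v'$ and has the same local algebras as $E/F$ at $S$. There are infinitely many choices, and $\pi_E$ has only finitely many self-twists. So we may also assume that $\pi_{EF'}$ is cuspidal.

By Step 1, $\pi_{F'}$ has a base change $\pi''$ to $KF'$. By the uniqueness statement above, applied over $F'$, we have $\pi''=(\pi'_a)_{KF'}$ for some $a$. By (2.1), for almost all places $t$ of $F'$,
$$I_t(\pi'')=\mathrm{rec}_t(\pi_{F'})\oplus\bigoplus_{j=1}^rI_t\bigl((\pi_E\otimes\omega^j)_{EF'}\bigr).$$
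Both sides are unramified at the places above $v$ and $v'$. By Lemma 2.1 they are equal there too.

At such a place $t$, the $r$ places of degree two in $KF'$ contribute exactly the last sum. Cancelling it shows that $a\in\mathcal E_v\cap\mathcal E_{v'}$. This proves part (1).

### Induction

Let $\sigma$ be cuspidal over $K$. There are three cases.

*Case 1: $\sigma_L$ is not cuspidal.* Then $\sigma=\mathrm{AI}_L^K\Sigma_0$ for some $\Sigma_0$, and $\mathrm{AI}_E^F\mathrm{AI}_L^E\Sigma_0$ is the induction.

*Case 2: $\Sigma=\sigma_L$ is cuspidal and $\nu$-invariant.* The involution $c$ permutes the $\ell$ descents of $\Sigma$ to $E$. As $\ell$ is odd, it fixes one of them, which is then of the form $\pi_E$. By part (1), $\pi_K$ exists. After twisting $\pi$ by $\eta$ if necessary, $\pi_K=\sigma$. By (2.1), the induction of $\sigma$ is
$$\pi\boxplus\mathrm{AI}_E^F(\pi_E\otimes\omega)\boxplus\dots\boxplus\mathrm{AI}_E^F(\pi_E\otimes\omega^r).$$

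*Case 3: $\Sigma=\sigma_L$ is cuspidal and not $\nu$-invariant.* Choose $\pi$ with $\pi_E=\mathrm{AI}_L^E\Sigma$. By part (1), after twisting $\pi$ by $\eta$ if necessary,
$$\pi_K=\sigma\boxplus\mathrm{AI}_L^K\Sigma^{\nu}\boxplus\dots\boxplus\mathrm{AI}_L^K\Sigma^{\nu^r}.$$
Apply $I_v$, and use (2.1) together with $\pi_E\otimes\omega\cong\pi_E$. For almost all $v$ this gives
$$\mathrm{rec}_v(\pi)\oplus I_v(\Sigma)^{\oplus r}=I_v(\sigma)\oplus I_v(\Sigma)^{\oplus r}.$$
So $\pi$ is the induction of $\sigma$. ∎

## 9. Proofs of the corollaries

**Proof of Corollary B.** The class of groups in question is closed under subgroups and quotients. Let $\Gamma_1$ be a maximal subgroup of such a group $\Gamma$.

The quotient of $\Gamma$ by the core of $\Gamma_1$ is a primitive solvable group $W\rtimes\overline\Gamma_1$. Here $W$ is the Fitting subgroup, and it is a faithful irreducible $\overline\Gamma_1$-module over a prime field. By hypothesis, $\overline\Gamma_1$ is an elementary abelian $2$-group. Hence $W$ has prime order and $|\overline\Gamma_1|\le2$.

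It follows that every subextension is a tower whose steps are cyclic of prime degree or as in Theorem A. The lifts extend to isobaric representations summand by summand, so they can be composed along the tower.

A nilpotent normal subgroup acts trivially on every chief factor. So all chief factors of $\Gamma$ have prime order, and $\Gamma$ is supersolvable. Its irreducible representations are therefore induced from characters of subgroups. They are automorphic by class field theory and automorphic induction. ∎

**Proof of Corollary C.** Let $L/F$ be the $D_{10}$-extension cut out by the projective image modulo $E_{2^4}$, and define $E$ and $K$ as in §2.

The restriction $\rho_E$ is irreducible. Otherwise it would have an irreducible two-dimensional constituent, whose projective image would be a quotient of $E_{2^4}\rtimes C_5$. The only quotients are $1$, $C_5$ and the whole group, and none is the projective image of an irreducible two-dimensional representation. Since $5\nmid4$, the restriction $\rho_L$ is irreducible as well.

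By Martin's theorem [Ma, Theorem 1], an irreducible representation into $\mathrm{GSp}_4(\mathbb C)$ with projective image $E_{2^4}\rtimes C_5$ is automorphic. So $\rho_E$ corresponds to a cuspidal representation. It is $c$-invariant, hence of the form $\pi_E$.

The projective image of $\rho_K$ is a $2$-group, so the image of $\rho_K$ is nilpotent. By [AC], $\rho_K$ corresponds to a cuspidal $\sigma$.

We finish with Tunnell's argument [Tu]. By Theorem A, $\pi_K$ exists. The representations $\pi_K$ and $\sigma$ have the same cuspidal base change to $L$. After twisting $\pi$ by $\eta$ if necessary, $\pi_K=\sigma$.

Every finite place of $F$ that is unramified in $L$ has a place of degree one above it in $E$ or in $K$. Hence $\pi$ corresponds to $\rho$ at almost all places. It follows that $L(s,\rho)=L(s,\pi)$ [Ma, Proposition 2.1], and this function is entire. ∎
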